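\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumitem,hyperref}

\newtheorem{thmX}{Theorem}
\renewcommand{\thethmX}{\Alph{thmX}}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\Aff}{\mathbf{A}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\Qcm}{\Q^{\mathrm{cm}}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\BU}{\mathrm{BU}}
\newcommand{\BSG}{\mathrm{BSG}}
\newcommand{\GU}{\mathrm{G/U}}
\newcommand{\GO}{\mathrm{G/O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\eps}{\varepsilon}
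\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Maps}{Maps}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\art}{art}

\title{Galois symmetry of smooth structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An automorphism of $\CC$ identifies the profinite homotopy type of a variety with that of its conjugate.
We show that for simply connected smooth projective varieties this identification has trivial smooth normal invariant whenever the automorphism fixes the roots of unity.
This answers the smooth case of a question of Sullivan for such varieties.
We deduce that an automorphism preserves the diffeomorphism types of all simply connected varieties of abelian type and dimension at least three if and only if it acts as the identity or as complex conjugation on the maximal abelian extension of the union of all CM fields.
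\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\parskip 0.4em

\section*{Introduction}

In \cite{Se1}, J.-P.~Serre discovered that a smooth complex projective variety $X$ need not be homeomorphic to its conjugate $\sigma X$ under an automorphism $\sigma$ of $\CC$.
\'Etale homotopy theory nevertheless gives an equivalence of profinite completions
\[ \eps : \wh{X} \to \wh{\sigma X}, \]
which we call the \emph{Galois equivalence}.
D.~Sullivan \cite{Su1} asked how these equivalences move manifold structures.
R.~Hu \cite{Hu} answered the question for \emph{topological} structures on simply connected varieties of dimension at least three: the action of $\Gal(\overline{\Q}/\Q)$ factors through its abelianization.

Smooth structures present a further difficulty.
Topological normal invariants can be described by K-theory and ordinary cohomology, on which the Galois action is understood.
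Smooth normal invariants are maps to $\GO$, and so also involve the cokernel of the J-homomorphism.
Our first result says that the Galois symmetry remains abelian.

\begin{thmX}\label{thm:A}
Let $X$ be a smooth projective variety and $\sigma\in\Aut(\CC)$, with $X$ and $\sigma X$ simply connected.
If $\sigma$ fixes all roots of unity, then the Galois equivalence is normal in the sense of Definition~\ref{defn:normal}.
That is, its profinite normal invariant vanishes in $\GU$, and a fortiori in $\GO$.
\end{thmX}

Applying this to $\sigma'\sigma^{-1}$, we see that the smooth normal invariant of a Galois equivalence depends only on the cyclotomic character of the automorphism.

The equivalence $\eps$ is not a map of manifolds, so it remains to ask which $\sigma$ preserve the diffeomorphism type.
When fundamental groups are allowed, essentially none do \cite{BCG,GJ}.
Charles \cite{Ch} showed that the real cohomology algebra can change, and Schreieder \cite{Sc} gave simply connected examples of this.

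We give a complete answer for simply connected varieties of \emph{abelian type}, meaning those whose motive for absolute Hodge cycles lies in the Tannakian category generated by abelian varieties.
The varieties of abelian type include:
\begin{enumerate}[label=(\alph*)]
\item varieties whose rational cohomology is spanned by algebraic cycles;
\item K3 surfaces, Fermat hypersurfaces and unirational threefolds \cite[II, \S6]{DMOS}, and cubic fourfolds \cite[\S7]{An};
\item products of varieties of abelian type, projective bundles over them, and their blow-ups along centres of abelian type (such as curves or abelian varieties).
\end{enumerate}
Let $\Qcm\subset\CC$ be the union of all CM fields, and let $\Omega$ be its maximal abelian extension.

\begin{thmX}\label{thm:B}
For $\sigma\in\Aut(\CC)$, the following conditions are equivalent:
\begin{enumerate}[label=\upshape(\roman*)]
\item The restriction of $\sigma$ to $\Omega$ is the identity or complex conjugation.
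\item If $X$ is a smooth projective variety of abelian type and dimension at least $3$, with $X$ and $\sigma X$ simply connected, then $X$ and $\sigma X$ are diffeomorphic.
\item If $X$ is a smooth projective rational variety of abelian type and dimension at least $3$, then the graded rings $H^*(X;\Z)$ and $H^*(\sigma X;\Z)$ are isomorphic.
\end{enumerate}
\end{thmX}

See Subsects.~\ref{ssec:proofA} and \ref{ssec:proofB}.
The link between the two results is Theorem~\ref{thm:criterion}, which does not assume abelian type: a normal equivalence yields a diffeomorphism as soon as its effect on adelic cohomology can be approximated by suitable rational isomorphisms.
Abelian type is used only to find these approximations, and we make no claim that they exist in general.

Several of the techniques are borrowed.
The proof of Theorem~\ref{thm:A} combines the Galois action on sphere bundles from Sullivan's proof of the Adams conjecture \cite{Su2} with the reduction to monomial bundles from that of Becker--Gottlieb \cite{BG}.
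The use of nilpotent simplicial groups to compare integral and profinite homotopy types is due to Wilkerson \cite{Wi}.
Recording linear algebra in the cohomology ring of a blow-up is a method of Voisin \cite{Vo}, applied to conjugation in \cite{Ch,Sc}.
The detection of CM types by signs comes from \cite{Ch}, and the final class field computation is close to Wei's work on moduli fields of CM motives \cite{We}.

\subsection{Conventions and notation}

\subsubsection{}
We do not distinguish a complex variety from its space of complex points, nor a quotient stack from the corresponding homotopy quotient.
We write $\sigma X = X\otimes_{\CC,\sigma}\CC$.
Complex conjugation is denoted by $c$, the cyclotomic character by $\chi$, and the ring $\wh{\Z}\otimes\Q$ by $\Af$.

\subsubsection{}
A space is \emph{good} if it is connected, with finite fundamental group and finitely generated higher homotopy groups.
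For a good space $K$ we write $\wh K$ for its profinite completion, the limit of the $\pi$-finite spaces under $K$.
The homotopy groups of $\wh K$ are the completions of those of $K$, and $K\to\wh K$ is an isomorphism on cohomology with finite coefficients \cite{AM,Su2}.

\subsubsection{}
We denote by $\BSG$ the classifying space of oriented stable spherical fibrations, and by $\GU$ the fibre of the infinite loop map $J:\BU\to\BSG$.
The homotopy groups of $\BSG$ are finite.
Thus $J$ extends to $\wh{\BU}$, with fibre $\wh{\GU}$, and $\BSG$ also classifies oriented stable fibrations in completed spheres \cite{Su2}.
Thom spectra are normalized so that the Thom class has degree zero.

\section{Galois equivalences}

\subsection{Schemes and stacks}

\subsubsection{}
The profinite \'etale homotopy type of a scheme of finite type over $\CC$ depends only on the underlying scheme.
It is naturally equivalent to the profinite completion of the space of complex points; see \cite[Thm.~12.9]{AM}, and \cite{Ca} for the $\infty$-categorical statement.
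Since $\sigma X\to X$ is an isomorphism of schemes, we obtain equivalences
\begin{equation}\label{eq:maps}
\Maps(\sigma X,Z)\simeq\Maps(X,Z),
\end{equation}
natural in $X$ and in the $\pi$-finite space $Z$.

\subsubsection{}
Both sides of \eqref{eq:maps} are \'etale sheaves in $X$.
An equivalence of such sheaves extends uniquely to Artin stacks \cite[\S3.2]{Kh}.
We therefore have an equivalence $\eps$ between the pro-$\pi$-finite homotopy types of $X$ and $\sigma X$, natural in the Artin stack $X$.
When both are good, it gives the Galois equivalence $\eps:\wh X\to\wh{\sigma X}$.

\subsubsection{}\label{sssec:tate}
If $X$ is defined over $\Q$, then $\eps$ is a self-equivalence.
It acts on $H^2(B\Gm;\wh\Z)$ and $H^2(\mathbf{P}^r;\wh\Z)$ through the cyclotomic character.
In particular it acts trivially on these groups when $\chi(\sigma)=1$.

\subsection{Vector bundles}

\subsubsection{}
Let $V$ be a complex vector bundle of rank $n\ge2$ on a good space $K$, with stable classifying map $\kappa_V:K\to\BU$.
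Let $V^\circ$ be the complement of the zero section.
Then $\wh{V^\circ}\to\wh K$ is an oriented fibration with fibre $\wh{S}^{2n-1}$, stably classified by $J\wh\kappa_V$.

Let $(K',V')$ be a second such pair.
Suppose that $e$ is an equivalence from the arrow $\wh{V^\circ}\to\wh K$ to the arrow $\wh{V'^\circ}\to\wh{K'}$ which preserves the orientations of the fibres.
It determines a homotopy
\[ h(e): J\wh\kappa_V\simeq J\wh\kappa_{V'}e. \]
The obstruction to lifting $h(e)$ to a homotopy $\wh\kappa_V\simeq\wh\kappa_{V'}e$ is a class
\[ o(e)\in[K,\wh{\GU}]. \]
This class is natural under pullback and depends only on the homotopy class of $e$ as an equivalence of arrows.
It vanishes when $e$ is the identity.

\begin{prop}\label{prop:bundle}
Suppose $\chi(\sigma)=1$.
Let $V$ be an algebraic vector bundle of rank $n\ge2$ on a variety $X$, with $X$ and $\sigma X$ good.
Then the Galois equivalence of the arrow $V^\circ\to X$ preserves the orientations of the fibres, and $o(\eps)=0$.
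\end{prop}

\begin{proof}
By naturality of $\eps$ for the classifying morphism $X\to B\GL_n$, it is enough to treat the universal bundle.

Let $T=\Gm^n\rtimes\Sigma_n$ be the group of monomial matrices.
Up to homotopy, $BT\to B\GL_n$ is a bundle of closed manifolds of Euler characteristic $1$.
The composite of its transfer with the projection is therefore a homology equivalence of $\Sigma^\infty (B\GL_n)_+$, hence an equivalence \cite{BG}.
As $\wh{\GU}$ is an infinite loop space, the map
\[ [B\GL_n,\wh{\GU}]\to[BT,\wh{\GU}] \]
is injective.
Both assertions will follow if we show that $\eps$ is homotopic to the identity on the completion of the arrow
\begin{equation}\label{eq:arrow}
[(\Aff^n\smallsetminus0)/T]\to[\Aff^n/T].
\end{equation}

Consider first the arrow $\alpha$ from $\mathcal{O}=[\Gm/\Gm]$ to $\mathcal{A}=[\Aff^1/\Gm]$.
Its completion is the inclusion of a point in $K(\wh\Z,2)$.
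A self-equivalence of this arrow is determined up to homotopy by its effect on $H^2$.
By (\ref{sssec:tate}), $\eps$ is homotopic to the identity on $\wh\alpha$.

For $I\subseteq\{1,\dots,n\}$ put
\[ \mathcal{U}_I=\prod_{i\in I}\mathcal{O}\times\prod_{i\notin I}\mathcal{A}. \]
These open substacks of $\mathcal{A}^n$ form a $\Sigma_n$-equivariant cube, the $n$th external power of $\alpha$.
Completion preserves finite products of good spaces, and $\eps$ is natural for the projections.
By the universal property of products, the action of $\eps$ on the completed equivariant cube is the $n$th external power of its action on $\wh\alpha$.
It is therefore homotopic to the identity.

Finally, the $\mathcal{U}_{\{i\}}$ form an open cover of $[(\Aff^n\smallsetminus0)/\Gm^n]$.
The homotopy type of \eqref{eq:arrow} is thus obtained from $\operatorname{colim}_{I\ne\varnothing}\mathcal{U}_I\to\mathcal{U}_\varnothing$ by taking homotopy $\Sigma_n$-orbits.
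Completion, regarded as a functor to pro-$\pi$-finite spaces, preserves colimits.
Hence $\eps$ is homotopic to the identity on the completion of \eqref{eq:arrow}.
\end{proof}

\section{Normal invariants}

\subsection{Normal equivalences}

\subsubsection{}\label{sssec:eta}
Let $X$ be a compact complex manifold of dimension $d$.
We write $\nu_X:X\to\BU$ for its stable normal bundle and $\rho_X\in\pi_{2d}\Th(\nu_X)$ for the Pontryagin--Thom class.

Let $f:X\to Y$ be a homotopy equivalence of degree one between such manifolds.
By the uniqueness of the Spivak fibration \cite[I.4]{Br}, there is exactly one class of homotopies $h_f:J\nu_X\simeq J\nu_Yf$ for which the induced map of Thom spectra takes $\rho_X$ to $\rho_Y$.
The obstruction to lifting $h_f$ to $\BU$ is the complex normal invariant
\[ \eta(f)\in[X,\GU]. \]
If it vanishes, then so does the normal invariant of $f$ in smooth surgery theory.
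The profinite form of the condition $\eta(f)=0$ is as follows.

\begin{defn}\label{defn:normal}
Let $X$ and $Y$ be simply connected compact complex manifolds.
An equivalence $e:\wh X\to\wh Y$ is \emph{normal} if there is a homotopy $h:\wh\nu_X\simeq\wh\nu_Ye$ of maps to $\wh{\BU}$ such that the induced equivalence $(e,h)_*$ of profinitely completed Thom spectra takes $\rho_X$ to $\rho_Y$.
\end{defn}

\subsection{Proof of Theorem~\ref{thm:A}}\label{ssec:proofA}

\subsubsection{}
Choose an embedding $i:X\to P=\mathbf{P}^r$ of codimension $n\ge2$, with normal bundle $V$.
Then $\nu_X=\kappa_V+\nu_Pi$.

The map $\wh P\to K(\wh\Z,2)$ has fibre $\wh{S}^{2r+1}$, so self-maps of $\wh P$ are classified by their effect on $H^2$.
By (\ref{sssec:tate}) we can choose a homotopy from the identity of $\wh P$ to $\eps$.
Composing it with $\wh\nu_P$ gives a homotopy $h_P:\wh\nu_P\simeq\wh\nu_P\eps$.
The map $(\eps,h_P)_*$ is homotopic to the identity, and so fixes $\rho_P$.

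\subsubsection{}
Let $D$ be the deformation to the normal bundle of $X$ in $P$.
Its fibres over $1$ and $0$ give morphisms of pairs over $P$
\begin{equation}\label{eq:zigzag}
(P,P\smallsetminus X)\to(D,D\smallsetminus(X\times\Aff^1))\leftarrow(V,V^\circ).
\end{equation}
Pull $\nu_P$ back to each pair and form the relative Thom spectrum.
By the tubular neighbourhood theorem both arrows become equivalences, and the resulting map
\[ \Th(\nu_P)\to\Th(\nu_P)/\Th(\nu_P|_{P\smallsetminus X})\simeq\Sigma^{2n}\Th(\nu_X) \]
is the Pontryagin--Thom collapse.
It takes $\rho_P$ to $\rho_X$.
The conjugate of \eqref{eq:zigzag} is the same diagram for $\sigma X\subset P$, and its collapse takes $\rho_P$ to $\rho_{\sigma X}$.

\subsubsection{}
The variety $D$ is simply connected: it contains $P\times\Gm$ as the complement of the divisor $V$, and a meridian of $V$ generates $\pi_1(P\times\Gm)$.
Since $n\ge2$, all the varieties in \eqref{eq:zigzag} and in its conjugate are simply connected.

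Thus $\eps$ identifies the completion of \eqref{eq:zigzag} with that of its conjugate, over the self-equivalence $\eps$ of $\wh P$.
Together with $h_P$, it identifies the two diagrams of completed Thom spectra.
Since $\rho_P$ is fixed, the equivalence so obtained on the last pair takes $\rho_X$ to $\rho_{\sigma X}$.

The relative Thom spectrum of the last pair is that of the fibrewise smash product of the sphere bundle of $V$ with $J\nu_Pi$.
The equivalence in question is therefore induced by the homotopy
\[ h(\eps)+Jh_Pi:\ J\wh\nu_X\simeq J\wh\nu_{\sigma X}\eps. \]
By Proposition~\ref{prop:bundle}, $h(\eps)$ lifts to a homotopy $h_V$ in $\wh{\BU}$.
Then $h=h_V+h_Pi$ exhibits $\eps$ as normal.
\qed

\section{Approximation}

\subsection{A criterion for diffeomorphism}

\subsubsection{}
For finite complexes $X$ and $Y$, let $\mathcal{J}$ be the affine $\Q$-scheme of graded algebra isomorphisms $H^*(Y;\Q)\to H^*(X;\Q)$.
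If $X$ and $Y$ are simply connected, an equivalence $e:\wh X\to\wh Y$ gives a point $e^*\in\mathcal{J}(\Af)$.
We give the $\Af$-points of an affine scheme the adelic topology.

\begin{thm}\label{thm:criterion}
Let $X$ and $Y$ be simply connected smooth projective varieties of dimension $d\ge3$.
Let $S\subseteq\mathcal{J}(\Q)$ be the set of isomorphisms which preserve the Chern classes and the orientation.
If there is a normal equivalence $e:\wh X\to\wh Y$ such that $e^*$ lies in the closure of $S$, then $X$ and $Y$ are diffeomorphic.
\end{thm}

The proof is in Subsect.~\ref{ssec:proofcrit}.
We first construct homotopy equivalences close to $e$.

\begin{prop}\label{prop:approx}
Let $X$ and $Y$ be simply connected, rationally formal finite complexes.
Let $e:\wh X\to\wh Y$ be an equivalence such that $e^*$ lies in the closure of a subset $S\subseteq\mathcal{J}(\Q)$.
Let $q:Y\to Z$ be a map to a connected space with finite homotopy groups.
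Then there is a homotopy equivalence $f:X\to Y$ with $f^*\in S$ and $qf\simeq\wh qe|_X$.
\end{prop}

\subsection{Proof of Proposition~\ref{prop:approx}}

\subsubsection{}
Fix an integer $k$ larger than the dimensions of $X$ and $Y$.
We may replace $Z$ by its $k$th Postnikov stage.
After multiplying $Z$ by Eilenberg--MacLane spaces, we may also assume that $q^*$ is surjective on mod $p$ cohomology for each prime $p$ at which $H^*(X;\Z)$ or $H^*(Y;\Z)$ has torsion.

It is now enough to find a map $f$ with $qf\simeq\wh qe|_X$ such that $f^*$ lies in $S$ and is as close to $e^*$ as we please.
Indeed, such an $f$ agrees with $e$ on mod $p$ cohomology at the primes just mentioned.
If $f^*$ is close enough to $e^*$, it is an isomorphism on integral cohomology modulo torsion, which takes care of the other primes.
Thus $f$ is a homology equivalence.

\subsubsection{}
Represent $X$ and $Y$ by finite simplicial sets, the latter with one vertex.
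Let $N$ be the quotient of Kan's loop group of $Y$ by a term of its lower central series, and put $B=\overline{W}N$.
By Curtis's connectivity theorem \cite{Cu}, we can choose this term so that $Y\to B$ is $(k+2)$-connected.
Then $[X,Y]=[X,B]$, and $q$ extends over $B$.

In each degree $N$ is finitely generated, torsion-free and nilpotent.
Let $\mathbf{N}$ be its Malcev hull, a simplicial unipotent group over $\Q$.
The degreewise profinite completion $\wh N$ is a compact open subgroup of $\mathbf{N}(\Af)$ in each degree, and
\begin{equation}\label{eq:lattice}
\wh N\cap\mathbf{N}(\Q)=N.
\end{equation}
Completion is exact on finitely generated nilpotent groups and preserves their cohomology with finite coefficients.
Hence $\overline{W}\wh N\simeq\wh B$, and $q$ factors up to homotopy through $\overline{W}(N/N^m)$ for some $m$.
Here $N^m$ is the subgroup generated by $m$th powers.

\subsubsection{}\label{sssec:gauge}
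For a commutative $\Q$-algebra $R$, put $B(R)=\overline{W}\mathbf{N}(R)$.
As $X$ is finite, the simplicial maps $X\to B(R)$ are the $R$-points of an affine $\Q$-scheme $\mathcal{Z}$ of finite type.

Such maps are the same as twisting functions, and two of them are homotopic exactly when the twisting functions differ by a gauge transformation \cite[\S\S20--21]{Ma}.
A gauge transformation is a degree-preserving function $X\to\mathbf{N}(R)$ which commutes with the degeneracies and with the faces $d_i$ for $i>0$.
These functions are the $R$-points of a unipotent algebraic group $\mathcal{G}$, acting algebraically on $\mathcal{Z}$.
As a variety $\mathcal{G}$ is an affine space, so $\mathcal{G}(\Q)$ is dense in $\mathcal{G}(\Af)$.

\subsubsection{}
Write $A(-)$ for Sullivan's algebra of polynomial forms, and $M_X$, $M_Y$, $M_B$ for minimal models.
We recall why there is a bijection
\begin{equation}\label{eq:model}
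[X,B(R)]\simeq[M_B,A(X)\otimes R],
\end{equation}
natural in $R$.

The cosimplicial algebra of regular functions on $\overline{W}\mathbf{N}$ computes $H^*(B;\Q)$, because in each degree the algebraic cohomology of $\mathbf{N}$ is the rational cohomology of $N$ (Nomizu's theorem \cite{No}).
Choose a quasi-isomorphism from $M_B$ to the Thom--Whitney totalization of this algebra.
Evaluation on simplices gives a natural map
\[ B(R)\to\Hom(M_B,A(\Delta^\bullet)\otimes R). \]
Both sides have homotopy groups $\pi_*(B)\otimes R$.
For $R=\Q$ the map is an equivalence, since both sides are rationalizations of $B$.
A homomorphism of vector groups in characteristic zero is linear, so the map is an equivalence for every $R$.
This gives \eqref{eq:model}.
Under this bijection, the induced map on cohomology is pullback of regular cocycles.

\subsubsection{}
Let $\mathcal{I}$ be the affine scheme of isomorphisms $M_Y^{\le k}\to M_X^{\le k}$ between the differential subalgebras generated in degrees at most $k$.
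Passing to cohomology in degrees at most $k$ gives a morphism $\mathcal{I}\to\mathcal{J}$.
It is surjective because $X$ and $Y$ are formal.
The automorphisms of $M_Y^{\le k}$ which act trivially on cohomology in these degrees form a unipotent group.
For both facts see \cite[\S\S6 and 12]{Su3}.

Thus $\mathcal{I}$ is a torsor under a unipotent group over the affine scheme $\mathcal{J}$.
Such a torsor is trivial, so
\begin{equation}\label{eq:product}
\mathcal{I}\simeq\mathcal{J}\times\Aff^u
\end{equation}
over $\mathcal{J}$, for some $u$.

Since $k>\dim X$, a point of $\mathcal{I}(R)$ determines a class in \eqref{eq:model}.
Conversely, every class which induces an isomorphism $H^*(Y;R)\to H^*(X;R)$ arises in this way.
Indeed, it lifts to a quasi-isomorphism $M_Y\otimes R\to M_X\otimes R$.
By minimality this is an isomorphism over each residue field of $R$, and hence is an isomorphism.

Choose a simplicial map representing the class of the universal point of $\mathcal{I}$.
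This is a morphism of schemes $s:\mathcal{I}\to\mathcal{Z}$ such that $s(\theta)$ represents the class of $\theta$, for all $R$ and all $\theta\in\mathcal{I}(R)$.

\subsubsection{}
Represent the composite $X\to\wh X\to\wh Y\to\wh B$ by a simplicial map $\wh z:X\to\overline{W}\wh N$, and regard $\wh z$ as a point of $\mathcal{Z}(\Af)$.
A regular cocycle has a multiple which is integer-valued on $B$, and which then extends continuously to $\overline{W}\wh N$.
Thus $\wh z$ induces $e^*$ on cohomology.
By the above and (\ref{sssec:gauge}), we can write
\[ \wh z=\wh g\cdot s(\wh\theta), \]
where $\wh g\in\mathcal{G}(\Af)$ and $\wh\theta\in\mathcal{I}(\Af)$ lies over $e^*$.

Choose $g\in\mathcal{G}(\Q)$ close to $\wh g$.
By \eqref{eq:product} and the hypothesis on $e^*$, choose $\theta\in\mathcal{I}(\Q)$ close to $\wh\theta$ and lying over $S$.
Then $z=g\cdot s(\theta)\in\mathcal{Z}(\Q)$ is close to $\wh z$.

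For sufficiently close choices, $z$ takes values in $\overline{W}\wh N$ and has the same image as $\wh z$ in $\overline{W}(N/N^m)$.
By \eqref{eq:lattice}, $z$ is a map $X\to B$.
Lift it to $f:X\to Y$.
Then $qf\simeq\wh qe|_X$, and $f^*$ is the image of $\theta$ in $S$.
\qed

\subsection{Proof of Theorem~\ref{thm:criterion}}\label{ssec:proofcrit}

\subsubsection{}\label{sssec:W}
Let $j\ge1$ kill the torsion subgroup of the finitely generated abelian group $[X,\GU]$.
Write $g/u\to bu$ for the map of connective spectra underlying $\GU\to\BU$.
Let $W$ be the infinite loop space of the cofibre of
\[ g/u\xrightarrow{\ j\ }g/u\to bu. \]
Then $J$ factors as $\BU\to W\to\BSG$, and the second map has fibre $\Omega^\infty((g/u)/j)$.
In particular $W$ has finite homotopy groups.
Let $w_X:X\to W$ and $w_Y:Y\to W$ be the images of the normal bundles.

Suppose $f:X\to Y$ is a homotopy equivalence with $f^*\in S$.
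Since $f$ preserves rational Chern classes and $\GU\to\BU$ is a rational equivalence, $\eta(f)$ is torsion.
If $h_f$ lifts to a homotopy $w_X\simeq w_Yf$, then $\eta(f)$ is also divisible by $j$, and hence is zero.

\subsubsection{}
Let $F\subset\pi_{2d}\Th(\nu_Y)$ be the subgroup of classes of degree zero.
By Atiyah duality it is the reduced stable cohomotopy group $\widetilde\pi^0(Y)$, so it is finite.
If $m$ is its order, then $F$ injects into $\pi_{2d}(\Th(\nu_Y)/m)$.

We claim that $w_Y$ has a factorization $Y\xrightarrow{q}Z\xrightarrow{w}W$, where $Z$ is connected with finite homotopy groups, such that
\begin{equation}\label{eq:inj}
q_*:\pi_{2d}(\Th(\nu_Y)/m)\to\pi_{2d}(\Th(w)/m)
\end{equation}
is injective.

The factorizations through such spaces $Z$ form a cofiltered $\infty$-category.
For a finite abelian group $\Lambda$, the colimit of the groups $H^*(Z;\Lambda)$ is $H^*(Y;\Lambda)$: one realizes a class by multiplying $Z$ by an Eilenberg--MacLane space, and kills a class which vanishes on $Y$ by passing to its fibre.

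The Pontryagin dual of $\pi_*(-/m)$ is a cohomology theory with finite coefficient groups.
By the Thom isomorphism and the Atiyah--Hirzebruch spectral sequence, the duals of the maps \eqref{eq:inj} become an isomorphism in the colimit.
Their common target is finite, so one of them is surjective.
This proves the claim.

\subsubsection{}
The varieties $X$ and $Y$ are rationally formal \cite{DGMS,Su3}.
Proposition~\ref{prop:approx} gives a homotopy equivalence $f$ with $f^*\in S$, and a homotopy $\ell:\wh qe|_X\simeq qf$.

Let $h$ exhibit $e$ as normal.
Project $h$ to $W$ and concatenate with $w\ell$, to obtain a homotopy $h':w_X\simeq w_Yf$.
By construction $\ell$ is a homotopy over $W$ between $\wh q\circ(e,h)$ and $q\circ(f,h')$.
Therefore
\[ q_*(f,h')_*\rho_X=\wh q_*(e,h)_*\rho_X=q_*\rho_Y \]
in $\pi_{2d}(\Th(w)/m)$.

As $f$ has degree one, $(f,h')_*\rho_X-\rho_Y$ lies in $F$.
It vanishes by the injectivity of \eqref{eq:inj}.
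By the uniqueness in (\ref{sssec:eta}), $h'$ lifts $h_f$.
Thus $\eta(f)=0$ by (\ref{sssec:W}).

The manifolds are simply connected of real dimension $2d\ge6$, and $L_{2d+1}(\Z)=0$.
The surgery exact sequence \cite[Chap.~10]{Wa} now shows that $f$ is homotopic to a diffeomorphism.
\qed

\section{Example: varieties of abelian type}

In this section $X$ is a smooth projective variety of dimension at least $3$, and both $X$ and $\sigma X$ are simply connected.

\subsection{Algebraic cohomology}

\begin{cor}
Suppose $H^*(X;\Q)$ is spanned by algebraic cycles.
If $\sigma$ fixes all roots of unity, then $X$ and $\sigma X$ are diffeomorphic.
\end{cor}

\begin{proof}
Since $\chi(\sigma)=1$, the map $\eps^*$ takes the class of $\sigma C$ to the class of $C$, for every algebraic cycle $C$ on $X$.
Thus $\eps^*$ is defined over $\Q$ and preserves the Chern classes and the orientation.
Apply Theorems~\ref{thm:A} and \ref{thm:criterion}.
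\end{proof}

\subsection{Abelian motives}

\subsubsection{}\label{sssec:tannaka}
Let $A$ be a nonzero abelian variety, with Mumford--Tate group $\mathbf{G}\subset\GL(H_1(A;\Q))$.
Let $\mathcal{T}$ be the Tannakian category of motives for absolute Hodge cycles generated by $A$; it contains $\Q(1)$.
By Deligne's theorem that Hodge classes on abelian varieties are absolute, the Betti fibre functor $\omega$ identifies $\mathcal{T}$ with the category of representations of $\mathbf{G}$ \cite[I, Thm.~2.11; II, \S6]{DMOS}.

Let $\mathcal{P}$ be the $\mathbf{G}$-torsor of tensor isomorphisms $\omega\to\omega\circ\sigma$.
Its points are the isomorphisms $H_1(A)\to H_1(\sigma A)$ which take each Hodge tensor $t$ of weight zero to its conjugate $\sigma t$.
\'Etale cohomology gives a point $\eps\in\mathcal{P}(\Af)$.

\subsubsection{}\label{sssec:shimura}
The Hodge structure $x$ of $A$ determines a Shimura datum $(\mathbf{G},\mathcal{D})$ of Hodge type.
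Its reflex field $E$ is contained in the reflex field of any CM point, and so in $\Qcm$.
For a compact open subgroup $U\subset\mathbf{G}(\Af)$, the variety
\[ \mathrm{Sh}_U=\mathbf{G}(\Q)\backslash\mathcal{D}\times\mathbf{G}(\Af)/U \]
has a canonical model over $E$.
We use two of its properties:
\begin{enumerate}[label=(\alph*)]
\item Its complex points classify abelian varieties up to isogeny with Hodge tensors and level structure.
The point $[x',g]$ corresponds to the Hodge structure $x'$ on $H_1(A;\Q)$, with the given tensors and the level structure $gU$.
The group $\Aut(\CC/E)$ acts by conjugating these data \cite[\S\S7 and 14]{Mi}.
\item Its connected components are defined over the maximal abelian extension $E^{\ab}$ \cite[2.6.3]{De}.
\end{enumerate}

\begin{thm}\label{thm:abelian}
Suppose the motive of $X$ lies in $\mathcal{T}$.
If $\sigma$ fixes $E^{\ab}$, then $X$ and $\sigma X$ are diffeomorphic.
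\end{thm}

\begin{proof}
Fix $U$ and write $\sigma[x,1]=[x',g]$.
By (a), there is $a\in\mathcal{P}(\Q)$ with $\eps\in agU$.
By (b), the points $[x,1]$ and $[x',g]$ lie on the same component, so $g\in\mathbf{G}(\Q)U$.
Thus $\eps\in\mathcal{P}(\Q)U$.
Since $U$ is arbitrary, $\eps$ lies in the closure of $\mathcal{P}(\Q)$.

The point $\eps$ acts trivially on $\Q(1)\otimes\Af$, because $\chi(\sigma)=1$.
As $\Q^\times$ is discrete in $\Af^\times$, every $a\in\mathcal{P}(\Q)$ close enough to $\eps$ acts trivially on $\Q(1)$.

The cup product, the Chern classes and the trace map of $X$ are morphisms in $\mathcal{T}$.
The inverse of such an $a$ therefore gives an algebra isomorphism $H^*(\sigma X;\Q)\to H^*(X;\Q)$ which preserves the Chern classes and the orientation.
These isomorphisms approximate $\eps^*$.
We conclude by Theorems~\ref{thm:A} and \ref{thm:criterion}.
\end{proof}

\section{Example: blow-ups along abelian varieties}

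\subsection{The construction}

\subsubsection{}
For an abelian variety $B$, we regard $\NS(B)_\Q$ as a space of alternating forms on $H_1(B;\Q)$.

\begin{lem}\label{lem:blowup}
Let $B$ be an abelian variety of dimension $g\ge2$.
There is a smooth projective rational variety $X$ of abelian type and dimension at least $3$ with the following property.
If $H^*(X;\Z)\simeq H^*(\sigma X;\Z)$ as graded rings, then there are an isomorphism $f:H_1(B;\Z)\to H_1(\sigma B;\Z)$ and a number $\delta\in\Q^\times$ such that $f^*(\sigma\psi)=\delta\psi$ for all $\psi\in\NS(B)_\Q$.
\end{lem}

\begin{proof}
Choose very ample classes $\psi_1,\dots,\psi_{m-1}$ forming a basis of $\NS(B)_\Q$, and let $\psi_m$ be their sum.
For large $n\ge g+2$, choose distinct integers $n_1,\dots,n_m$ in $[n,2n-1]$ and embeddings $B\to\mathbf{P}^{n_i}$ with hyperplane classes $\psi_i$.
Let $X$ be the blow-up of $\prod_i\mathbf{P}^{n_i}$ along $B$, and let $k$ be the codimension of $B$.

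The group $H^2(X;\Q)$ has a basis consisting of the hyperplane classes $h_i$ and the exceptional class $e$.
Put $r=1+\max_i n_i$.
Then $r\le k-1$, and $r\le n_i+n_j$ for $i\ne j$.

Suppose that $y=\sum a_ih_i+be$ satisfies $y^r=0$.
Restricting to a fibre $\mathbf{P}^{k-1}$ of the exceptional divisor gives $b=0$.
The inequality $r\le n_i+n_j$ then shows that at most one $a_i$ is nonzero.
Hence the solutions of $y^r=0$ form the union of the lines $\Q h_i$.
These lines are distinguished by their orders of nilpotence.

A ring isomorphism $H^*(X;\Z)\to H^*(\sigma X;\Z)$ therefore takes each $h_i$ to a nonzero multiple of $\sigma h_i$.
Modulo these classes, it takes $e$ to a nonzero multiple of $\sigma e$.

The blow-up formula gives an isomorphism $H^1(B;\Z)\to H^3(X;\Z)$, written $\alpha\mapsto\widetilde\alpha$, and
\[ \int_X\widetilde\alpha\,\widetilde\beta\,h_i^{g-1}e^{k-2}=\pm\int_B\alpha\,\beta\,\psi_i^{g-1}. \]
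Moreover $\widetilde\alpha\widetilde\beta$ is killed by every monomial of degree $g$ in the $h_j$.
Our isomorphism thus preserves each of the displayed forms up to a nonzero scalar.

The right-hand side is a nonzero multiple of the form dual to $\psi_i$.
Dualizing the isomorphism on $H^3$, we obtain $f$ with $f^*(\sigma\psi_i)=\delta_i\psi_i$ for some $\delta_i\in\Q^\times$.
The relation $\psi_m=\sum_{i<m}\psi_i$ forces all the $\delta_i$ to be equal.
\end{proof}

\begin{cor}\label{cor:cm}
Suppose $\sigma$ satisfies condition \textup{(iii)} of Theorem~\ref{thm:B}.
Let $A$ have complex multiplication by an order in a CM field $K$, and let $\lambda$ be a polarization whose Rosati involution is complex conjugation on $K$.
Then there is an isomorphism $H_1(A;\Z)\to H_1(\sigma A;\Z)$ which is $K$-linear on rational homology and pulls $\sigma\lambda$ back to a rational multiple of $\lambda$.
\end{cor}

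\begin{proof}
Apply Lemma~\ref{lem:blowup} to $B=A\times A$, and let $\psi=\lambda\oplus\lambda$.
For a hermitian matrix $u\in M_2(K)$, the form $\psi(u-,-)$ lies in $\NS(B)_\Q$, and its conjugate is $(\sigma\psi)(u-,-)$.
It follows that $f$ commutes with $u$.

The hermitian matrices generate $M_2(K)$ as a $\Q$-algebra.
Hence $f$ is the sum of two copies of an isomorphism of the required kind.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}\label{ssec:proofB}

\subsubsection{}
A variety is diffeomorphic to its complex conjugate, so each of the three conditions is unchanged when $\sigma$ is replaced by $c\sigma$.
In the notation of (\ref{sssec:shimura}) we have $E^{\ab}\subset\Omega$.
Thus (i) implies (ii) by Theorem~\ref{thm:abelian}.
Smooth projective rational varieties and their conjugates are simply connected, so (ii) implies (iii).
We assume (iii) from now on.

\subsubsection{}
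Let $K\subset\CC$ be a Galois CM field.
We view CM types as subsets of $\Gal(K/\Q)$.
Let $(A,\lambda)$ be as in Corollary~\ref{cor:cm}, of type $\Phi$; then $\sigma A$ has type $\sigma\Phi$.

Fix $\xi\in K^\times$ with $\overline\xi=-\xi$.
The space $H_1(A;\R)$ is a sum of planes indexed by the infinite places of $K$.
The quadratic form $\lambda(\xi x,x)$ is definite on each plane.
Up to a universal sign convention, its sign there is that of $\operatorname{Im}\varphi(\xi)$, where $\varphi$ is the element of $\Phi$ inducing the place.
Corollary~\ref{cor:cm} therefore gives
\begin{equation}\label{eq:types}
\sigma\Phi\in\{\Phi,c\Phi\}.
\end{equation}

Suppose that $\sigma$ is neither $1$ nor $c$ on $\Qcm$.
Choose $K$ of degree at least $8$ on which the same is true.
Pick $\varphi\in\Gal(K/\Q)$ different from $1$, $\sigma$ and $\sigma^{-1}$ modulo $c$.
Then $1,\sigma,\varphi,\sigma\varphi$ are distinct modulo $c$, so some CM type $\Phi$ contains $1,\sigma,\varphi,c\sigma\varphi$.
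Now $\sigma\Phi$ contains both $\sigma\in\Phi$ and $\sigma\varphi\notin\Phi$, contradicting \eqref{eq:types}.

After replacing $\sigma$ by $c\sigma$ if necessary, we may thus assume that $\sigma$ fixes $\Qcm$.
In particular $\chi(\sigma)=1$.

\subsubsection{}
Let $K$ be any Galois CM field.
The Artin map $\art$ from the finite id\`eles of $K$ to $\Gal(K^{\ab}/K)$ is surjective, and its kernel is the closure of $K^\times$.
Choose a finite id\`ele $s$ with $\art(s)=\sigma|_{K^{\ab}}$.
For a CM type $\Phi$ put
\[ t_\Phi=\prod_{\varphi\in\Phi}\varphi^{-1}(s). \]
Suppose that $A$ has type $\Phi$ and that $H_1(A;\Z)$ is a lattice $\mathfrak{a}\subset K$.
The main theorem of complex multiplication \cite[Thm.~18.6]{Sh} says that $H_1(\sigma A;\Z)$ is then $K$-linearly isomorphic to $t_\Phi^{-1}\mathfrak{a}$.

Take $\mathfrak{a}$ to be the order $\mathcal{O}_n=\Z+n\mathcal{O}_K$.
By Corollary~\ref{cor:cm}, we have $t_\Phi\in K^\times\wh{\mathcal{O}}_n^\times$ for every $n$.
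An element $u\in\wh{\mathcal{O}}_n^\times$ satisfies $u/\overline u\equiv1$ modulo $n$.
Letting $n$ vary, we find $\art(t_\Phi/\overline t_\Phi)=1$.

On the other hand $t_\Phi\overline t_\Phi=N_{K/\Q}(s)$ lies in $\Q^\times$, because $\chi(\sigma)=1$.
Hence $\art(t_\Phi)^2=1$.

Choose $\Phi$ containing $1$, and let $\Phi'$ be obtained from it by replacing $1$ with $c$.
Then $t_\Phi/t_{\Phi'}=s/\overline s$, so $\art(s/\overline s)^2=1$.
The fields $K^{\ab}$ exhaust $\Omega$, and we conclude that
\begin{equation}\label{eq:square}
(\sigma\cdot c\sigma^{-1}c)^2=1\quad\text{in }\Gal(\Omega/\Qcm).
\end{equation}

\subsubsection{}
The field $\Qcm$ is obtained by adjoining $i$ to the field of totally real numbers.
The absolute Galois group of the latter field is topologically generated by the conjugates $c'$ of $c$.
That of $\Qcm$ is therefore topologically generated by the products $cc'$, and conjugation by $c$ inverts each of these.
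Thus $c$ acts by inversion on the abelian group $\Gal(\Omega/\Qcm)$, and \eqref{eq:square} becomes $\sigma^4=1$.

Finally, $\Qcm$ contains all roots of unity, so it has cohomological dimension at most one \cite[II.3.3]{Se2}.
It follows that $H^1(\Qcm,\Q/\Z)$ is divisible, and that its dual $\Gal(\Omega/\Qcm)$ is torsion-free.
Hence $\sigma$ fixes $\Omega$, which proves (i).
\qed

\end{document}
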